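# Specializations of Newton Polygons of Crystals

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $p$ be a prime. We determine all pairs $(\nu,\nu')$ of polygons that occur, for some $n$, as the generic and a special normalized Newton polygon of an $F^n$-crystal over a smooth variety of characteristic $p$. A pair occurs if and only if $\nu'$ is above $\nu$ and passes through each break point of $\nu$ at which the slope increases by more than $1$. Thus the theorems of Grothendieck–Katz and of Drinfeld–Kedlaya are the only restrictions. If $\nu$ has no such break point, we realize the pair by a geometrically irreducible local system on a Fermat curve. As applications, we solve Grothendieck's specialization problem for $F$-crystals of arbitrary slopes up to multiples, and we show that the inequalities of V. Lafforgue describe exactly the $p$-adic slopes of cuspidal automorphic representations of $\mathrm{GL}_r$ over function fields.

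**KEY WORDS:** $F$-crystal, Newton polygon, specialization, break point, hypergeometric sheaf, Gauss sum.

**MSC 2020:** 11F70, 11T23, 11T24, 14F30, and 14G17.

## 1 Introduction

Let $p$ be a prime and let $r\in\mathbb N^*$. By a *polygon* of length $r$ we mean a nondecreasing sequence $\nu=(\nu_1,\ldots,\nu_r)$ of rational numbers, called its *slopes*. Its graph joins the points $(j,\nu(j))$, where $\nu(j)=\nu_1+\cdots+\nu_j$. The differences $\nu_{j+1}-\nu_j$ are its *gaps*. A polygon $\nu'$ of length $r$ is *above* $\nu$ if $\nu'(j)\ge\nu(j)$ for all $j$ and $\nu'(r)=\nu(r)$.

Let $S$ be a smooth irreducible variety over a perfect field of characteristic $p$, with generic point $\eta$. Let $\mathcal C$ be an $F^n$-crystal of rank $r$ over $S$ in the sense of [K1] and [LV]. For $x\in S$, let $\nu_x$ be the polygon formed by the Newton slopes of $\mathcal C_x$ divided by $n$. With this normalization, $\nu_x$ does not change when $\mathcal C$ is replaced by an iterate.

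The purity theorems of de Jong–Oort, Vasiu, and Li–Vasiu describe the loci in $S$ along which $\nu_x$, or one of its break points, persists (see [dJO], [V], and [LV], Theorem 1). They do not say which changes of $\nu_x$ actually take place. This question goes back to Grothendieck's letter to Barsotti (see [G], Appendix). Two necessary conditions are known, due to Grothendieck–Katz and to Drinfeld–Kedlaya, and we give them a name.

**Definition 1.** A pair $(\nu,\nu')$ of polygons of length $r$ is *admissible* if

(i) $\nu'$ is above $\nu$, and

(ii) we have $\nu'(j)=\nu(j)$ for each $j$ such that $\nu_{j+1}-\nu_j>1$.

For $p$-divisible groups condition (ii) is empty. Grothendieck conjectured that (i) is then sufficient, and Oort proved this with the help of purity (see [O1] and [O2]). For loop groups, where there is no connection, the analogue of (i) is also sufficient (see [Vi]). For crystals of arbitrary slopes the connection imposes (ii). We show that it imposes nothing else.

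**Theorem 1.** *Let $\nu$ and $\nu'$ be polygons of length $r$ with nonnegative slopes. The following statements are equivalent.*

**(a)** *There exist $n\in\mathbb N^*$, an $F^n$-crystal of rank $r$ over a smooth irreducible variety $S$ over a perfect field of characteristic $p$, and a point $x\in S$, such that $\nu_\eta=\nu$ and $\nu_x=\nu'$.*

**(b)** *The pair $(\nu,\nu')$ is admissible.*

**(c)** *Statement (a) holds with $S$ a smooth affine curve over a finite field and with $x$ a closed point.*

The new implication is (b) $\Rightarrow$ (c). We deduce it from a global statement. We fix a prime $\ell\ne p$, an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$, and a valuation $v$ of $\overline{\mathbb Q}$ with $v(p)=1$. A lisse $\overline{\mathbb Q}_\ell$-sheaf $\mathcal V$ on a curve over a finite field is *algebraic* if all its Frobenius eigenvalues belong to $\overline{\mathbb Q}$. Its polygon $\nu_x(\mathcal V)$ at a closed point $x$ is then formed by the numbers $v(\lambda)/[k(x):\mathbb F_p]$, where $\lambda$ runs through the Frobenius eigenvalues at $x$. By [DK], Theorem 1.3.3, all but finitely many of these polygons are equal to a *generic polygon*, all of them are above it, and its gaps are at most $1$ if $\mathcal V$ is indecomposable. Here is the converse.

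**Theorem 2.** *Let $\nu$ be a polygon of length $r$ whose gaps are at most $1$, and let $\nu'$ be above $\nu$. Then there exist a power $q$ of $p$ and a geometrically irreducible algebraic lisse sheaf of rank $r$ on the projective Fermat curve of degree $q-1$ over $\mathbb F_q$, whose generic polygon is $\nu$ and whose polygon at each point at infinity is $\nu'$.*

There is no restriction on $p$, on $r$, or on the multiplicities of the slopes. For $m\in\mathbb N^*$, let $\nu^{[m]}$ be the polygon obtained by repeating each slope of $\nu$ exactly $m$ times. For $F$-crystals (i.e., for $n=1$) we get the following.

**Corollary 1.** *A pair $(\nu,\nu')$ of polygons with nonnegative slopes is admissible if and only if, for some $m\in\mathbb N^*$, there exists an $F$-crystal over a smooth curve over a finite field of characteristic $p$ whose generic Newton polygon is $\nu^{[m]}$ and whose Newton polygon at some closed point is $\nu'^{[m]}$.*

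Let $\rho_r=(\frac{1-r}{2},\frac{3-r}{2},\ldots,\frac{r-1}{2})$. We consider cuspidal automorphic representations of $\mathrm{GL}_r$ with central character of finite order over function fields of characteristic $p$. At an unramified place, the Satake parameters of such a representation define a polygon in the same way as Frobenius eigenvalues do. V. Lafforgue proved that this polygon is above $\rho_r$ (see [La2], Corollary 2.2).

**Corollary 2.** *Every polygon above $\rho_r$ is the polygon at some place of an everywhere unramified representation of this kind. In particular, for $r\ge2$ the largest gap that occurs at an unramified place is exactly $r/2$.*

Drinfeld and Kedlaya gave examples with a gap greater than $1$ at a special point for $r\in\{3,4\}$ (see [DK], Subsection 1.2 and Appendix A). Like them, we use the hypergeometric sheaves of Katz [K2]. The step function that governs the slopes of these sheaves is the one that governs hypergeometric Hodge numbers (see [F] and [QX]). Our lower bound for the generic polygon comes from a theorem of Adolphson–Sperber [AS], which Qin and Xu applied to hypergeometric sums in [QX]. The new ingredient is the choice of the parameters. We prescribe their relative position on the circle $\mathbb R/\mathbb Z$ along a whole Frobenius orbit, one base $p$ digit at a time. The underlying dictionary between digits and shuffles is classical (see [BD]).

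Section 2 contains the reduction steps. Theorem 2 is proved in Section 3. In Section 4 we deduce Theorem 1 and the corollaries. Our method gives no control on the integers $n$ and $m$ (see Remark 1).

## 2 Standard reduction steps

### 2.1 From $F^n$-crystals to $F$-crystals

Let $\mathcal C=(\mathcal M,\phi)$ be an $F^n$-crystal over $S$, and let $\Phi_S$ be the Frobenius endomorphism of $S$. The crystal $\bigoplus_{i=0}^{n-1}(\Phi_S^i)^*\mathcal M$ has a Frobenius structure that permutes the summands cyclically, using $\phi$ once and the identity $n-1$ times. We get an $F$-crystal $\mathcal C^\sharp$ of rank $nr$. Its $n$-th iterate is $\bigoplus_{i=0}^{n-1}(\Phi_S^i)^*\mathcal C$, and so its Newton polygon at $x$ is $\nu_x^{[n]}$. A pair $(\nu,\nu')$ is admissible if and only if $(\nu^{[n]},\nu'^{[n]})$ is admissible.

### 2.2 The necessity of admissibility

We recall why (a) implies (b) in Theorem 1. By Subsection 2.1 we can assume that $n=1$. Condition (i) is [K1], Corollary 2.3.2.

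Suppose that $\nu_{j+1}-\nu_j>1$. By [DK], Theorem 1.1.5, the generic gaps of an indecomposable convergent $F$-isocrystal over $S$ are at most $1$. Hence the $F$-isocrystal of $\mathcal C$ is a direct sum $\mathcal E_1\oplus\mathcal E_2$, where $\mathcal E_1$ has generic slopes $\nu_1,\ldots,\nu_j$ and $\mathcal E_2$ has the remaining ones. We apply (i) to the two summands. The slopes of $\mathcal E_1$ at $x$ are at most $\nu_j$ and have sum $\nu(j)$, while those of $\mathcal E_2$ are at least $\nu_{j+1}$. Thus $\nu'(j)=\nu(j)$.

### 2.3 On the gaps of $\nu$

Let $(\nu,\nu')$ be admissible. We cut both sequences after each index $j$ with $\nu_{j+1}-\nu_j>1$. By (ii), each resulting piece of $\nu'$ is above the corresponding piece of $\nu$, and the gaps of the latter are at most $1$.

Suppose that (c) holds for each piece, with curves $S_i$ and points $x_i$. After extending the ground fields, we can assume that they are equal and that the $x_i$ are rational. After shrinking the $S_i$, we choose étale morphisms $S_i\to\mathbb A^1$ that map $x_i$ to $0$. Let $S$ be the connected component of their fiber product which contains the point $(x_i)_i$. The direct sum of the pull backs to $S$ of suitable iterates of the given crystals realizes $(\nu,\nu')$.

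Therefore, to prove that (b) implies (c), we can assume that all gaps of $\nu$ are at most $1$.

### 2.4 On the end point of $\nu$

Let $c\in\mathbb Q$. A twist by the constant sheaf of rank $1$ on which the Frobenius of $\mathbb F_q$ acts as $q^c$ adds $c$ to all slopes. So it suffices to prove Theorem 2 up to adding the same rational number to all slopes of $\nu$ and $\nu'$, and we can assume that $\nu(r)=\nu'(r)=0$. For $r=1$ both theorems are trivial. Until the end of Subsection 4.1 we assume that $r\ge2$.

## 3 Proof of Theorem 2

In Subsections 3.1 and 3.2 we express the two polygons of a hypergeometric sheaf as averages, over a Frobenius orbit, of data that depend only on the order of the parameters on the circle. In Subsection 3.3 we construct a periodic sequence of orders with the desired averages. In Subsection 3.4 we realize it by actual parameters.

We write $\{\xi\}\in[0,1)$ for the fractional part of $\xi$.

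### 3.1 Hypergeometric sheaves on Fermat curves

Let $q=p^n$ and $N=q-1$. We embed $\overline{\mathbb F}_p$ into the residue field of $v$, and we denote by $\omega_E$ the resulting Teichmüller character of a finite field $E$. For $\gamma\in N^{-1}\mathbb Z/\mathbb Z$ and $E\supseteq\mathbb F_q$, let $\chi_\gamma=\omega_E^{-(|E|-1)\gamma}$. These characters form the trace function of a Kummer sheaf $\mathcal L_\gamma$ on $\mathbb G_m$ over $\mathbb F_q$. We fix a nontrivial additive character $\psi$ of $\mathbb F_p$ and extend it to each $E$ via the trace. By Stickelberger's theorem, the Gauss sum $g(\gamma)=\sum_{x\in\mathbb F_q^\times}\chi_\gamma(x)\psi(x)$ satisfies

$$v(g(\gamma))=\sum_{k=0}^{n-1}\{p^k\gamma\}.\tag{1}$$

This also holds for $\gamma=0$, and with $\bar\psi$ in place of $\psi$.

Let $\alpha_1,\ldots,\alpha_r,\beta_1,\ldots,\beta_r\in N^{-1}\mathbb Z$ satisfy the following condition.

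$(*)$ *These $2r$ numbers are distinct, they belong to $[0,\frac12)$, and $\sum_i\alpha_i-\sum_i\beta_i\notin\mathbb Z$.*

Let $\mathcal H$ be the hypergeometric sheaf on $\mathbb G_m$ attached in [K2], Section 8.2 to $\psi$ and to the characters $\chi_{\alpha_i}$ and $\chi_{\beta_i}$. Thus $\mathcal H[1]$ is the multiplicative $!$-convolution of the objects $(\mathcal L_\psi\otimes\mathcal L_{\alpha_i})[1]$ and $\mathrm{inv}^*(\mathcal L_{\bar\psi}\otimes\mathcal L_{-\beta_i})[1]$. The trace of Frobenius on $\mathcal H$ at $t\in E^\times$ is

$$-\sum_{\substack{x_i,y_i\in E^\times\\ x_1\cdots x_r=t\,y_1\cdots y_r}}\psi\Big(\sum_ix_i-\sum_iy_i\Big)\prod_i\chi_{\alpha_i}(x_i)\chi_{-\beta_i}(y_i).\tag{2}$$

By [K2], Theorem 8.4.2, the following properties hold.

- The sheaf $\mathcal H$ is lisse of rank $r$ and geometrically irreducible on $\mathbb G_m-\{1\}$, and it is the middle extension of this restriction.
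- The inertia group at $0$ acts as on $\bigoplus_i\mathcal L_{\alpha_i}$, and the one at $\infty$ acts as on $\bigoplus_i\mathcal L_{\beta_i}$.
- The inertia group at $1$ acts through a tame pseudoreflection, whose determinant is the Kummer character defined by $\sum_i\beta_i-\sum_i\alpha_i$.

For $k\in\mathbb N$ we define a function on $\mathbb R/\mathbb Z$ by

$$z_k(\xi)=\sum_{i=1}^r\{p^k\alpha_i-\xi\}+\sum_{i=1}^r\{\xi-p^k\beta_i\}.$$

We put

$$A_j=\frac1n\sum_{k=0}^{n-1}z_k(p^k\alpha_j)\qquad\text{and}\qquad B_j=\frac1n\sum_{k=0}^{n-1}z_k(p^k\beta_j).$$

Let $X$ be the projective Fermat curve $U^N+V^N=1$ over $\mathbb F_q$. The morphism $\varpi:X\to\mathbb P^1$ given by $t=U^N$ is Galois with group $\mu_N\times\mu_N$. It is ramified exactly above $0$, $1$, and $\infty$, with index $N$.

**Proposition 1.** *The pull back of $\mathcal H$ to $\varpi^{-1}(\mathbb G_m-\{1\})$ extends to a geometrically irreducible algebraic lisse sheaf $\mathcal V$ on $X$. Its slopes at the points above $0$ are $A_1,\ldots,A_r$. Its slopes at the points above $\infty$ are $B_1,\ldots,B_r$.*

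**Proof:** By $(*)$, the pseudoreflection at $1$ has nontrivial determinant. Hence it is diagonalizable, of order dividing $N$. So all three inertia groups act through tame quotients of order dividing $N$, and the pull back extends to a lisse sheaf $\mathcal V$ on $X$.

By Clifford theory, $\mathcal V$ is geometrically irreducible unless $\mathcal H\otimes\mathcal K$ is geometrically isomorphic to $\mathcal H$ on $\mathbb G_m-\{1\}$ for some nontrivial character $\mathcal K$ of $\mu_N\times\mu_N$. Given such an isomorphism, the set of the $\alpha_i$ modulo $\mathbb Z$ is stable under translation by the exponent of $\mathcal K$ at $0$. A non-empty finite subset of $[0,\frac12)$ is stable under no nontrivial translation of $\mathbb R/\mathbb Z$. Hence $\mathcal K$ is unramified at $0$. The $\beta_i$ show in the same way that it is unramified at $\infty$. These two inertia groups generate $\mu_N\times\mu_N$, and so $\mathcal K$ is trivial. Thus $\mathcal V$ is geometrically irreducible.

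A constant twist of $\mathcal V$ has determinant of finite order and is therefore algebraic (see [La1], Theorem VII.6). The constant is algebraic by (2). So $\mathcal V$ is algebraic.

Let $\mathcal F=\mathcal H\otimes\mathcal L_{-\gamma}$. By the Künneth formula, the space $H^1_c(\mathbb G_{m,\overline{\mathbb F}_p},\mathcal F)$ has dimension $1$. Up to a root of unity, Frobenius acts on it as $\prod_ig(\alpha_i-\gamma)g(\gamma-\beta_i)$. By (1), this number has valuation $\sum_{k=0}^{n-1}z_k(p^k\gamma)$.

The sheaf $\mathcal F$ has no nonzero geometric global sections. So the sequence $0\to j_!\mathcal F\to j_*\mathcal F\to j_*\mathcal F/j_!\mathcal F\to0$, where $j:\mathbb G_m\to\mathbb P^1$ is the inclusion, gives a Frobenius equivariant injection

$$\mathcal F^{I_0}\oplus\mathcal F^{I_\infty}\hookrightarrow H^1_c(\mathbb G_{m,\overline{\mathbb F}_p},\mathcal F).$$

For $\gamma=\alpha_i$, the space $\mathcal F^{I_0}$ is a line. Hence Frobenius acts on it with valuation $nA_i$. The pull back of each $\mathcal L_\gamma$ by $\varpi$ is trivial over $\mathbb F_q$. Therefore the stalk of $\mathcal V$ at a point above $0$ is the direct sum of these $r$ lines, and its slopes are the $A_i$. Taking $\gamma=\beta_i$ gives the assertion above $\infty$. $\square$

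### 3.2 The generic polygon

We recall the bound of Adolphson–Sperber ([AS], Theorem 3.17; see also [QX], Subsection 4.1).

Let $E$ be a field with $p^e$ elements, and let $T$ be a split torus over $E$ of dimension $d$, with character lattice $\Lambda$. Let $f$ be a Laurent polynomial on $T$, and let $\Delta$ be the convex hull of $0$ and of the exponents of $f$. We assume that $\dim\Delta=d$ and that $f$ is *nondegenerate*: for each face of $\Delta$ not containing $0$, the corresponding part of $f$ has no critical point on $T$. Let $C$ be the cone spanned by $\Delta$. For $u\in C$, let $|u|$ be the least $c\ge0$ with $u\in c\Delta$.

An element $\delta\in(p^e-1)^{-1}\Lambda/\Lambda$ defines the character $x\mapsto\omega_E(x^{(p^e-1)\delta})^{-1}$ of $T(E)$. It also defines a polygon $H(\delta)$, whose slopes $h_j$ are given by

$$(1-Y)^d\sum_{u\in(\delta+\Lambda)\cap C}Y^{|u|}=\sum_jY^{h_j}.$$

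Let $L$ be the $L$-function of the sums of $\psi\circ f$ twisted by this character. The theorem says that $L^{(-1)^{d-1}}$ is a polynomial, and that its Newton polygon with respect to $v/e$ is above the average

$$\frac1e\sum_{k=0}^{e-1}H(p^k\delta).$$

For $d=1$ and $f=x$ this bound is the equality (1), which fixes the sign convention.

**Proposition 2.** *We assume that $z_k(p^k\alpha_1)\le\cdots\le z_k(p^k\alpha_r)$ for all $k$. Then the generic polygon of $\mathcal V$ is $(A_1,\ldots,A_r)$.*

**Proof:** Let $E\supseteq\mathbb F_q$ and let $t\in E^\times-\{1\}$. The sum (2) is taken over a translate of the torus of dimension $d=2r-1$ whose character lattice is

$$\Lambda=(\mathbb Z^r\oplus\mathbb Z^r)/\mathbb Z(1,\ldots,1;-1,\ldots,-1).$$

We have $f=\sum_ix_i-\sum_iy_i$, and $\delta$ is the class of $(\alpha_1,\ldots,\alpha_r;-\beta_1,\ldots,-\beta_r)$. The translation changes the Frobenius eigenvalues only by a root of unity.

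The exponents of $f$ are the images of the $2r$ standard basis vectors. They lie on the hyperplane where the sum of the coordinates is $1$, and so $|u|$ is the sum of the coordinates of $u$. Any $2r-1$ of them form a basis of $\Lambda$. Hence no proper part of $f$ has a critical point. At a critical point of $f$ itself, all the $x_i$ and $y_i$ are equal, which forces $t=1$. Thus $f$ is nondegenerate.

Each point of $C$ has a unique representative $(u;u')$ with nonnegative coordinates such that $\min_iu_i=0$. The point belongs to $\delta+\Lambda$ if and only if there exists $\gamma\in\mathbb R$ such that $u_i\equiv\alpha_i-\gamma$ and $u'_i\equiv\gamma-\beta_i$ modulo $\mathbb Z$ for all $i$. The $\alpha_i$ are distinct modulo $\mathbb Z$. So in this case there is exactly one $j$ with $u_j=0$, and $\gamma\equiv\alpha_j$. For a given $j$, the other $2r-1$ coordinates range freely over the sets $\{\alpha_i-\alpha_j\}+\mathbb N$ and $\{\alpha_j-\beta_i\}+\mathbb N$. Therefore

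$$\sum_{u\in(\delta+\Lambda)\cap C}Y^{|u|}=\frac{\sum_{j=1}^rY^{z_0(\alpha_j)}}{(1-Y)^{2r-1}}.$$

The same computation applies to $p^k\delta$. By our assumption we get

$$H(p^k\delta)=\big(z_k(p^k\alpha_1),\ldots,z_k(p^k\alpha_r)\big).$$

These polygons have period $n$ in $k$, and their average is $(A_1,\ldots,A_r)$.

It follows that the polygon of $\mathcal V$ at every closed point above $\mathbb G_m-\{1\}$ is above $(A_1,\ldots,A_r)$. Hence so is the generic polygon. On the other hand, $(A_1,\ldots,A_r)$ is the polygon at a point above $0$ by Proposition 1, and so it is above the generic polygon. Thus the two are equal. $\square$

### 3.3 A closed walk on words

By a *word* we mean a linear ordering of the $2r$ letters $a_1,\ldots,a_r,b_1,\ldots,b_r$. A word $w$ defines a path. Reading $w$ from left to right, we go up by $1$ at each $a_i$ and down by $1$ at each $b_i$. The path ends at the level at which it starts.

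The *height* $h_w(c)$ of a letter $c$ is the lower of the two levels joined by its step. The $a_i$ and the $b_i$ have the same multiset of heights. We choose the starting level so that this multiset has sum $0$, and we put

$$\mathbf a(w)=(h_w(a_1),\ldots,h_w(a_r)),\qquad\mathbf b(w)=(h_w(b_1),\ldots,h_w(b_r)).$$

A *move* replaces a concatenation $PQR$ by $PRQ$. We call $Q$ the *block* of the move. The subwords are allowed to be empty. So the identity is a move with empty block, and each cyclic rotation is a move. We will use three remarks.

1. The inverse of a move is a move.
2. Rotations do not change heights.
3. A block can be *transported* to any other place of a word by a rotation, a move, and a rotation. If the block has as many letters $a_i$ as letters $b_i$, and if the path has the same level at its old and new places, then no height changes.

**Lemma 1.** *Let $\nu$ and $\nu'$ be as in Theorem 2, with $\nu(r)=0$. There exist $n\in\mathbb N^*$ and words $w_k$, $k\in\mathbb Z/n\mathbb Z$, such that each $w_k$ is obtained from $w_{k+1}$ by a move with block $Q_k$, and such that the following properties hold.*

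**(a)** *Each sequence $\mathbf a(w_k)$ is nondecreasing.*

**(b)** *We have $\frac1n\sum_k\mathbf a(w_k)=\nu$ and $\frac1n\sum_k\mathbf b(w_k)=\nu'$.*

**(c)** *For each letter $c$ there exists $k$ such that $Q_k$ consists of $c$ alone.*

**(d)** *There exists $M\in\mathbb N$ with $p^M>2r$ such that $Q_M$ is a single letter and $Q_k$ is empty for all $k\in\{0,\ldots,2M\}-\{M\}$.*

**Proof:** *Step 1: writing $\nu$ and $\nu'$ as averages.* Let $s_1<\cdots<s_m$ be the distinct slopes of $\nu$. Let $I=\{1,\ldots,m-1\}$, and for $i\in I$ let $g_i=s_{i+1}-s_i\in(0,1]$.

A *placement* is a map $\pi:\{1,\ldots,r\}\to\{1,\ldots,m\}$ that takes each value $i$ as many times as $s_i$ occurs in $\nu$. Let $\pi_0$ be the nondecreasing placement. The vectors $s_\pi=(s_{\pi(1)},\ldots,s_{\pi(r)})$ are the vertices of the permutohedron $\Pi$ of $\nu$. Two vertices are joined by an edge exactly when the placements differ by exchanging a value $i$ with a value $i+1$.

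As $\nu'$ is above $\nu$, we have $\nu'\in\Pi$ by Rado's theorem [R]. Let $\mathcal P$ be the set of placements that give the vertices of the smallest face of $\Pi$ containing $\nu'$. The graph of this face is connected. As $\nu'$ is a rational point of its relative interior, we can write

$$\nu'=\sum_{\pi\in\mathcal P}\lambda_\pi s_\pi,$$

where the $\lambda_\pi$ are positive rational numbers with sum $1$.

We call a subset $J\subseteq I$ *allowed* if it contains every $i$ with $g_i=1$. For allowed $J$, the numbers

$$\lambda_J=\prod_{i\in J}g_i\prod_{i\in I-J}(1-g_i)$$

are positive and rational, and their sum is $1$. This is the place where we use that the gaps are at most $1$.

Let $h_J:\{1,\ldots,m\}\to\mathbb Q$ be the function such that $h_J(i+1)-h_J(i)$ is $1$ for $i\in J$ and is $0$ for $i\notin J$, normalized by $\sum_jh_J(\pi_0(j))=0$. The function $\sum_J\lambda_Jh_J$ has increments $g_i$ and satisfies the same normalization. Hence it is $i\mapsto s_i$. Therefore

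$$\sum_{J,\pi}\lambda_J\lambda_\pi\,h_J\circ\pi_0=\nu\qquad\text{and}\qquad\sum_{J,\pi}\lambda_J\lambda_\pi\,h_J\circ\pi=\nu',\tag{3}$$

where $J$ runs through the allowed subsets and $\pi$ runs through $\mathcal P$.

We say that a word $w$ has *type* $(J,\pi)$ if $\mathbf a(w)=h_J\circ\pi_0$ and $\mathbf b(w)=h_J\circ\pi$. We call the type *good* if $J$ is allowed and $\pi\in\mathcal P$. The next two steps produce a walk, by moves, that stays among words of good types and visits every good type.

*Step 2: changing $\pi$.* Given $\pi$, we say that $a_j$ has *class* $\pi_0(j)$ and that $b_j$ has class $\pi(j)$. A word is *standard* for $\pi$ if it has the form

$$P_1\,a^{(1)}\,P_2\,a^{(2)}\cdots P_m\,a^{(m)}\;b^{(m)}\cdots b^{(2)}\,b^{(1)}.$$

Here $a^{(i)}$ and $b^{(i)}$ are letters of class $i$, and $P_i$ is a concatenation of pairs $ab$ of letters of class $i$. Standard words exist and have type $(I,\pi)$.

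Let $b$ be a letter of class $i$ other than $b^{(i)}$. We write $P_i=P'\,a\,b\,P''$, and we let $R$ be the subword strictly between $a^{(i)}$ and $b^{(i)}$. We transport first $R$ and then $P''a^{(i)}b^{(i)}$, as follows:

$$P'\,a\,b\,P''\,a^{(i)}\,R\,b^{(i)}\;\longrightarrow\;P'\,a\,R\,b\,P''\,a^{(i)}\,b^{(i)}\;\longrightarrow\;P'\,P''\,a^{(i)}\,b^{(i)}\,a\,R\,b.$$

By the third remark above, no height changes. The result is again standard for $\pi$. In it, $b$ has taken the place of $b^{(i)}$, while the letters $b^{(i')}$ with $i'\ne i$ are the same as before.

Let $\pi'\in\mathcal P$ be joined to $\pi\in\mathcal P$ by an edge. By the previous paragraph, we can arrange that the two letters whose classes are to be exchanged are $b^{(i+1)}$ and $b^{(i)}$. They are adjacent. Transporting one past the other gives a standard word for $\pi'$, and all the words met on the way have type $(I,\pi)$ or $(I,\pi')$. As the graph on $\mathcal P$ is connected, we can reach in this way a standard word for each element of $\mathcal P$.

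*Step 3: changing $J$.* Let $w$ be standard for $\pi\in\mathcal P$ and let $J$ be allowed. For each $i\in I-J$, we transport $b^{(i)}$ to the place just after $a^{(i)}$. Let $w_J$ be the resulting word. In $w_J$, the height increases by $1$ from class $i$ to class $i+1$ if $i\in J$, and it does not change if $i\notin J$. Moreover, each $b^{(i)}$ has the same height as $a^{(i)}$. So $w_J$ has type $(J,\pi)$. Performing these transports one at a time, we meet only types $(J',\pi)$ with $J\subseteq J'\subseteq I$, and these are good.

*Step 4: adjusting the frequencies.* Moves are reversible. So Steps 2 and 3 give a closed walk in which each term is labelled by a good type that it has, and in which every good type occurs as a label.

We insert into this walk a full cycle of $2r$ rotations by one letter. This gives (c). We fix $M$ with $p^M>2r$, and we insert $M$ identity moves just before and just after one of these rotations. With a suitable indexing, this gives (d).

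We now choose $n$ such that, for each good type, $n\lambda_J\lambda_\pi$ is an integer at least equal to the number of terms labelled $(J,\pi)$. By inserting more identity moves, we make this number of terms exactly $n\lambda_J\lambda_\pi$. This preserves (c), and it preserves (d) after reindexing. The walk now has length $n$, and (b) follows from (3). Property (a) holds because each $h_J\circ\pi_0$ is nondecreasing. $\square$

### 3.4 End of the proof

We take $n$, $w_k$, $Q_k$, and $M$ as in Lemma 1, and we put $q=p^n$. For a letter $c$, let $d_k(c)=1$ if $c$ belongs to $Q_k$, and let $d_k(c)=0$ otherwise. We define

$$\xi_k(c)=\sum_{i\ge0}d_{k+i}(c)\,p^{-i-1}.$$

The digits have period $n$, and by (d) they are not all equal to $1$. Hence $\xi_k(c)\in(q-1)^{-1}\mathbb Z\cap[0,1)$ and $\xi_{k+1}(c)=\{p\,\xi_k(c)\}$.

**Lemma 2.** *If $c$ precedes $c'$ in $w_k$, then $\xi_k(c)<\xi_k(c')$.*

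**Proof:** By (c), there exists a least $i\ge0$ such that $d_{k+i}(c)\ne d_{k+i}(c')$. A move preserves the relative order of two letters that are both inside its block or both outside it. So $c$ precedes $c'$ in $w_{k+i}$ as well. As $Q_{k+i}$ is a final segment of $w_{k+i}$, we get $d_{k+i}(c)=0$ and $d_{k+i}(c')=1$. Thus

$$p^{i+1}\big(\xi_k(c')-\xi_k(c)\big)=1+\xi_{k+i+1}(c')-\xi_{k+i+1}(c)>0.\qquad\square$$

We take $\alpha_j=\xi_0(a_j)$ and $\beta_j=\xi_0(b_j)$, and we check $(*)$. These numbers are distinct by Lemma 2. By (d) we have

$$\xi_0(c)=p^{-M-1}\big(d_M(c)+p^{-M}\xi_{2M+1}(c)\big)<p^{-M}<\tfrac12.$$

Exactly one letter has $d_M(c)=1$. Hence $\sum_j\alpha_j-\sum_j\beta_j=p^{-M-1}(\pm1+\theta)$, where $|\theta|<rp^{-M}<\frac12$. This number is not an integer. So $(*)$ holds, and we have the sheaf $\mathcal V$ of Proposition 1.

The function $z_k$ is constant between consecutive points $\xi_k(c)$. It goes up by $1$ at each $\xi_k(a_j)$, and it goes down by $1$ at each $\xi_k(b_j)$. At each of these points it takes the lower of its two adjacent values. By Lemma 2, its graph on $[0,1)$ therefore follows the path of $w_k$. So there exists $\kappa_k\in\mathbb Q$ such that for all $j$ we have

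$$z_k(p^k\alpha_j)=h_{w_k}(a_j)+\kappa_k\qquad\text{and}\qquad z_k(p^k\beta_j)=h_{w_k}(b_j)+\kappa_k.$$

By (a), the assumption of Proposition 2 holds. Let $\kappa=\frac1n\sum_k\kappa_k$. By (b), we have $A_j=\nu_j+\kappa$ and $B_j=\nu'_j+\kappa$.

Propositions 1 and 2 now show that $\mathcal V$ is geometrically irreducible, that its generic polygon is $\nu+\kappa$, and that its polygon at the points at infinity is $\nu'+\kappa$. By Subsection 2.4, this proves Theorem 2. $\square$

## 4 Applications of Theorem 2

### 4.1 Proof of Theorem 1

Clearly (c) implies (a), and (a) implies (b) by Subsection 2.2. We prove that (b) implies (c). By Subsection 2.3, we can assume that the gaps of $\nu$ are at most $1$. Let $\mathcal V$ be the sheaf on $X$ constructed in Section 3. Its two polygons are $\nu$ and $\nu'$, up to a common rational shift. We have to replace it by an $F^n$-crystal of the same rank.

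*The field of traces.* Let $\gamma=\sum_i\alpha_i-\sum_i\beta_i$, and let $\mathcal V^0$ be the twist of $\mathcal V$ by the constant $(-g(\gamma))^{-1}$. Replacing $\psi(x)$ by $\psi(cx)$, with $c\in\mathbb F_p^\times$, multiplies both the sum (2) and the Gauss sum of $\chi_\gamma$ over $E$ by $\chi_\gamma(c)^{-1}$. By the Hasse–Davenport relation, the Frobenius traces of $\mathcal V^0$ above $\mathbb G_m-\{1\}$ therefore belong to $\mathbb Q(\mu_N)$. The same then holds at all points of $X$. Indeed, the conjugates of $\mathcal V^0$ over $\mathbb Q(\mu_N)$ exist as lisse sheaves on $X$ by [La1], Theorem VII.6, and they are isomorphic to $\mathcal V^0$ by Chebotarev's theorem.

*The isocrystal.* We fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$ that induces $v$. We apply Abe's theorem ([A], Theorem 4.2.2) to a constant twist of $\mathcal V^0$ with determinant of finite order, and we twist back. We get an irreducible $F$-isocrystal $\mathcal E$ on $X$ with coefficients in $\overline{\mathbb Q}_p$, which has the same Frobenius polynomials as $\mathcal V^0$. Their coefficients belong to the unramified extension $K=\mathbb Q_p(\mu_N)$ of $\mathbb Q_p$.

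By the Chebotarev theorem for isocrystals (see [A], Appendix), $\mathcal E$ is isomorphic to all its conjugates over $K$. So some direct sum of copies of $\mathcal E$ is defined by an irreducible object with coefficients in $K$, whose endomorphism ring is a central division algebra over $K$. A finite unramified extension of $K$ splits this algebra. Therefore, after replacing $n$ by a multiple, $\mathcal E$ is defined by an object of rank $r$ with coefficients in $W(\mathbb F_{p^n})[\frac1p]$.

We extend the ground field to $\mathbb F_{p^n}$. The underlying isocrystal then decomposes into $n$ eigenspaces for the action of the coefficients, and Frobenius permutes them cyclically. Each eigenspace is a convergent $F^n$-isocrystal of rank $r$ whose normalized slopes are those of $\mathcal E$. We choose one of them. After passing to an iterate and multiplying its Frobenius by an integral power of $p$, we can assume that its generic polygon is $\nu$ and that its polygon at a closed point $x$ is $\nu'$.

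*The crystal.* Let $S$ be an affine open neighborhood of $x$. By [B], Theorem 2.4.2, for some $c\in\mathbb N^*$ the restriction of our isocrystal to $S$, with its Frobenius multiplied by $p^c$, comes from an $F^n$-crystal. As $S$ is a curve, we can take this crystal to be locally free, by passing to its double dual. The slopes of $\nu$ are nonnegative, so the Newton slopes of this crystal are at least $c$ at every point. By [K1], Theorem 2.6.1, it is isogenous to an $F^n$-crystal whose Frobenius is divisible by $p^c$. Dividing that Frobenius by $p^c$, we obtain the crystal required in (c). $\square$

### 4.2 Proofs of Corollaries 1 and 2

Suppose that $(\nu,\nu')$ is admissible, and let $\mathcal C$ be an $F^n$-crystal as in Theorem 1 (c). The $F$-crystal $\mathcal C^\sharp$ of Subsection 2.1 realizes $(\nu^{[n]},\nu'^{[n]})$. The converse follows from Subsections 2.1 and 2.2. This proves Corollary 1.

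Let $\nu'$ be above $\rho_r$. We apply Theorem 2 with $\nu=\rho_r$. As $\rho_r(r)=0$, a twist by a constant of valuation $0$ makes the determinant of the resulting sheaf of finite order, without changing its slopes. By [La1], Theorem VI.9, the twisted sheaf corresponds to an everywhere unramified cuspidal representation whose Satake parameters are its Frobenius eigenvalues. This proves the first assertion of Corollary 2.

For $\nu'$ above $\rho_r$ and $1\le j<r$, we have

$$\nu'_j\ge\frac{\rho_r(j)}{j}=\frac{j-r}{2}\qquad\text{and}\qquad\nu'_{j+1}\le\frac{-\rho_r(j)}{r-j}=\frac j2.$$

So every gap of $\nu'$ is at most $r/2$. Equality holds for the polygon that has the slope $\frac{j-r}{2}$ with multiplicity $j$ and the slope $\frac j2$ with multiplicity $r-j$, and this polygon is above $\rho_r$. $\square$

### 4.3 Complements

By [LV], Theorem 1, the locus where a given break point persists is an affine scheme over the base. Theorem 1 determines which break points of the generic polygon can be lost together at one point.

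**Proposition 3.** *Let $\nu$ be a polygon with nonnegative slopes, and let $\mathcal B$ be a set of break points of $\nu$ other than its end points. The following statements are equivalent.*

**(a)** *There exist $n$, an $F^n$-crystal over a smooth curve with generic polygon $\nu$, and a point $x$, such that the break points of $\nu$ other than its end points which remain break points of $\nu_x$ are exactly those in $\mathcal B$.*

**(b)** *The set $\mathcal B$ contains every break point of $\nu$ at which the gap exceeds $1$.*

**Proof:** Suppose that $\nu_x$ is above $\nu$ and passes through a break point $(j,\nu(j))$ of $\nu$. Then $(\nu_x)_j\le\nu_j<\nu_{j+1}\le(\nu_x)_{j+1}$, and so this point is a break point of $\nu_x$. Hence (a) implies (b) by Theorem 1.

Conversely, assume (b). Let $\nu'$ be the polygon whose graph joins the end points of $\nu$ and the points of $\mathcal B$ by straight segments. The pair $(\nu,\nu')$ is admissible, and Theorem 1 gives (a). $\square$

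**Remark 1.** The integer $n$ that we obtain is a multiple of the length of the walk in Lemma 1, and it depends on the pair $(\nu,\nu')$. Suppose that both polygons have integral break points. We do not know whether one can then take $n=1$ in Theorem 1, which would mean taking $m=1$ in Corollary 1. When all slopes belong to $[0,1]$, the analogous statement over a formal base is Oort's theorem. We also do not prescribe a lattice in the special fiber or a Hodge polygon.

**Remark 2.** Completing the curve at $x$ in Theorem 1 (c) realizes every admissible pair with nonnegative slopes by an $F^n$-crystal over $\overline{\mathbb F}_p[[t]]$.
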